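\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[hidelinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sd}{sd}

\begin{document}

\title{\textbf{Optimal convergence rates and Gaussian fluctuations in homogenization of Monge--Amp\`ere equations with random measures}}
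\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the convergence rate and the limiting fluctuations in stochastic homogenization of the Monge--Amp\`ere equation. Let $\mu$ be a stationary random measure on $\R^n$ with unit intensity, a finite range of dependence and an exponential moment. It may be singular and may vanish on large sets, as a Poisson process does. For smooth data on a uniformly convex domain, let $u^\e$ and $u$ solve
\[
\det D^2u^\e=F\mu_\e,\qquad \det D^2u=F
\]
with common boundary values, where $\mu_\e(E)=\e^n\mu(E/\e)$. We show that $\E\|u^\e-u\|_{L^\infty}$ is at most of order
\[
\e^{n/2}\quad(n=2,3),\qquad \e^2|\log\e|\quad(n=4),\qquad \e^2|\log\e|^{2/n}\quad(n\ge5).
\]
These orders are attained by every such measure with positive asymptotic variance. In every dimension, $\e^{-n/2}(u^\e-\E u^\e)$ converges to the solution of the linearized equation driven by white noise.

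The proofs combine an exact linearization in Legendre variables, a cancellation in its quadratic remainder, and a H\"older estimate for differences of solutions which requires neither doubling nor periodicity.

\medskip
\noindent{\it Keywords}: Monge--Amp\`ere equations, stochastic homogenization, convergence rates, central limit theorem

\medskip
\noindent{\it MSC (2020)}: Primary 35B27; Secondary 35J96, 35R60, 60F05.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Main results}

This paper concerns the Dirichlet problem for the Monge--Amp\`ere equation with a rapidly oscillating random measure on the right-hand side. Let $n\ge2$ and let $\Omega\subset\R^n$ be a bounded smooth uniformly convex domain. Fix $\varphi\in C^\infty(\partial\Omega)$ and a positive $F\in C^\infty(\overline\Omega)$. Write $Q_z=z+[0,1)^n$ for $z\in\Z^n$.

Let $\mu$ be a random nonnegative locally finite Borel measure on $\R^n$. We assume that, for some constants $R_0,K_0\geq1$,
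\begin{itemize}
\item[(A1)] the law of $\mu$ is invariant under translations by $\Z^n$, and $\E\mu(Q_0)=1$;
\item[(A2)] the restrictions of $\mu$ to two Borel sets at distance greater than $R_0$ are independent;
\item[(A3)] $\E\exp(\mu(Q_0)/K_0)\le2$.
\end{itemize}
Examples include the Poisson process, random checkerboards whose density may vanish, and all normalized periodic measures. The asymptotic variance of $\mu$ is
\[
\sigma^2:=\sum_{z\in\Z^n}\operatorname{Cov}\bigl(\mu(Q_0),\mu(Q_z)\bigr)\in[0,\infty).
\]
Put $\mu_\e(E)=\e^n\mu(E/\e)$, and let $u^\e$ be the convex Alexandrov solution of
\begin{equation}\label{eq:osc}
\det D^2u^\e=F\mu_\e\quad\text{in }\Omega,\qquad u^\e=\varphi\quad\text{on }\partial\Omega.
\end{equation}
The effective problem is
\begin{equation}\label{eq:eff}
\det D^2u=F\quad\text{in }\Omega,\qquad u=\varphi\quad\text{on }\partial\Omega.
\end{equation}
Its solution is smooth and uniformly convex on $\overline\Omega$ by \cite{CNS}. Our first result gives the exact order of the error. Define
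\[
\omega_n(\e):=\begin{cases}\e^{n/2},&n=2,3,\\ \e^2|\log\e|,&n=4,\\ \e^2|\log\e|^{2/n},&n\ge5.\end{cases}
\]

\begin{Theorem}\label{thm:rate}
Assume {\rm(A1)--(A3)}. For every $p\in[1,\infty)$,
\begin{equation}\label{eq:upper}
\bigl(\E\|u^\e-u\|_{L^\infty(\Omega)}^p\bigr)^{1/p}\le C\omega_n(\e),\qquad\forall\,0<\e\le\tfrac12,
\end{equation}
where $C$ depends only on $n,p,\Omega,\varphi,F,R_0,K_0$. If $\sigma>0$, then
\begin{equation}\label{eq:lower}
\liminf_{\e\to0}\ \omega_n(\e)^{-1}\,\E\|u^\e-u\|_{L^\infty(\Omega)}>0.
\end{equation}
\end{Theorem}

The fluctuations are described by the linearized operator
\[
L\zeta:=U^{ij}\zeta_{ij}=\operatorname{div}(UD\zeta),\qquad U:=\cof D^2u.
\]

\begin{Theorem}\label{thm:clt}
Assume {\rm(A1)--(A3)}. For $g\in C^\infty(\overline\Omega)$, let $h$ solve $Lh=g$ in $\Omega$, $h=0$ on $\partial\Omega$. As $\e\to0$, the random variable
\[
\e^{-n/2}\int_\Omega g\,(u^\e-\E u^\e)\,dx
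\]
converges in law to a centered Gaussian of variance $\sigma^2\int_\Omega F^2h^2\,dx$. Moreover:
\begin{itemize}
\item[(i)] If $n\le3$, then $\e^{-n/2}(u^\e-u)$ converges in law in $C(\overline\Omega)$ to the centered Gaussian field $\Phi$ with $\Var\int_\Omega g\Phi=\sigma^2\int_\Omega F^2h^2$ for all $g$.
\item[(ii)] If $n\ge4$, there are $\beta,C>0$, depending only on $n,\Omega,\varphi,F,R_0,K_0$, such that
\[
\Var\left(\int_\Omega g\,u^\e\,dx-\int_\Omega hF\,d\mu_\e\right)\le C\e^{n+\beta}\|g\|_{C^1(\overline\Omega)}^2,\qquad\forall\,0<\e\le\tfrac12.
\]
\end{itemize}
\end{Theorem}

\begin{Remark}
The limit solves $L\Phi=\sigma F\dot W$ with zero boundary values, where $\dot W$ is white noise. It depends on $\mu$ only through $\sigma$. For $n\ge5$, its size $\e^{n/2}$ is much smaller than the uniform error, which is produced by rare concentrations of mass in balls of radius $\e|\log\e|^{1/n}$.
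\end{Remark}

\begin{Remark}
When $\sigma=0$, the bound \eqref{eq:upper} need not be sharp: for periodic $\mu$ the rate is $\e^2$ by \cite{JLTT2}. We have not tried to minimize the smoothness of $\Omega$, $\varphi$ and $F$.
\end{Remark}

\subsection{Related work}

For periodic densities, Caffarelli and Li \cite{CL04} obtained an algebraic rate on the way to their Liouville theorem. Jin, Li, Tran and Tu extended that theorem to periodic measures in \cite{JLTT1}. In \cite{JLTT2}, which is the starting point of the present paper, they found the optimal periodic rates, up to $\e^2$. Their arguments rely on bounded periodic correctors and on the fact that all cells have the same mass. Cui, Gu, Le, Wang and Zhou \cite{CGLWZ} proved a stability estimate in a negative norm of order one for densities between two positive constants. It needs no periodicity, and it gives the rate $\e$ in the periodic case. We know of no earlier sharp rate or limit theorem for \eqref{eq:osc} with random $\mu$.

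For uniformly elliptic equations in nondivergence form, quantitative stochastic homogenization was developed by Caffarelli and Souganidis \cite{CS}, Armstrong and Smart \cite{AS}, and Armstrong and Lin \cite{AL}. In divergence form, optimal estimates and Gaussian limits under a finite range of dependence are due to Armstrong, Kuusi and Mourrat \cite{AKM} and to Gloria and Otto \cite{GO}. These results do not cover \eqref{eq:osc}, whose solution is locally piecewise affine in the interior when, for instance, $\mu$ is a Poisson process.

Random Monge--Amp\`ere equations also arise in optimal transport to an empirical measure. The linearization proposed by Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} was justified by Ambrosio, Stra and Trevisan \cite{AST} and, down to small scales, by Goldman, Huesmann and Otto \cite{GHO}. Goldman and Huesmann \cite{GH} identified Gaussian fluctuations of the averaged displacement in dimensions two and three. Gonz\'alez-Sanz, Mordant and Sheng \cite{GMS} proved rates and a functional central limit theorem for empirical Brenier potentials. The results just listed on random transport concern independent sample points and do not treat the Dirichlet condition.

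\subsection{Ideas of the proof}

Formally, $L(u^\e-u)\approx F(\mu_\e-1)$. As in the matching literature, we make this precise by expanding the relation that a gradient map pushes one measure to another. This gives an exact equation
\[
L\psi=F(\mu_\e-1)-\partial_i\partial_jM^{ij}.
\]
Here $\psi$ is a Legendre-dual version of $u^\e-u$, and $M$ is quadratic in the displacement $X$ between the inverse gradient maps of $u^\e$ and $u$. No second derivative of $u^\e$ appears. We first solve the problem on a torus, where a blow-up argument gives $|X|\le C\ell$ with $\ell\approx\e|\log\e|^{1/n}$ for $n\ge3$. Each dyadic scale then contributes at most $C\ell^2$ to $L^{-1}\partial_i\partial_jM^{ij}$. A bound of this kind is enough for $n\le3$.

For $n\ge4$ we cannot afford the sum over scales. An energy estimate shows that $X$ is smaller than $\ell$ on average, and this handles the smallest and largest scales. At the remaining scales we compare with local Dirichlet problems. Stationarity makes the averages of $M$ nearly constant, so that $\partial_i\partial_j$ annihilates them.

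For $n\ge5$, our bounds for the remainder are much larger than the fluctuations. Moreover, (A2) supplies no Efron--Stein inequality. We therefore split the remainder into local pieces and condition on balls of increasing radius, in the spirit of \cite{AKM,GO}. The increments are controlled by the fluctuations of spatial averages of $u^\e$, multiplied by a small factor which comes from a H\"older estimate for differences of solutions. This closes an inequality for the variance across all scales.

Three devices are borrowed from \cite{JLTT2}: bounding cofactors by the volume of a gradient image, using the Poincar\'e inequality in Legendre variables, and using the potential as a barrier in the ABP estimate. Our H\"older estimate is a nonperiodic counterpart, valid up to the boundary, of one in \cite{JLTT1}. Both are large-scale substitutes for the theorem of Caffarelli and Guti\'errez \cite{CG}.

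\section{Preliminaries}

The letters $c,C$ stand for positive constants depending on the data, and $\e$ is always assumed small. We write $\lambda:=|\log\e|$, and we use the same symbol for a density and its measure. Fix an even smooth probability density $\eta$ supported in $B_1$, and set $\eta_r=r^{-n}\eta(\cdot/r)$.

We use freely the comparison principle, Alexandrov's estimate, and the solvability and weak stability of the Dirichlet problem on uniformly convex domains; see \cite[Chapter 2]{Fig}. If $v_0,v_1\in C(\overline D)$ are convex with Monge--Amp\`ere measures $\nu_0,\nu_1$, then
\begin{equation}\label{eq:tv}
\sup_D|v_1-v_0|\le\sup_{\partial D}|v_1-v_0|+C\operatorname{diam}(D)\,\bigl(|\nu_1-\nu_0|(D)\bigr)^{1/n}.
\end{equation}
To see this, add to either function the solution with measure $|\nu_1-\nu_0|$ and zero boundary values, and compare.

We extend $u$ to a smooth function on $\R^n$ with $cI\le D^2u\le CI$ and with $u-a_*|x|^2/2$ periodic under $\Lambda\Z^n$, for some large $a_*,\Lambda$. First take a compactly supported smooth extension, and add a suitable convex function of $\dist(\cdot,\Omega)$ which vanishes near $\overline\Omega$ and grows quadratically. Then take a regularized maximum with $a_*|x|^2/2-C$, and periodize. We regard $F=\det D^2u$ and $L$ as defined on $\T:=\R^n/\Lambda\Z^n$, and we take $\Lambda$ so large that $\Omega+B_{10}$ lies in a fundamental cube.

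\subsection{Displacements}

Let $v$ be convex on an open convex set $D$, with $\det D^2v=\nu$. Put $w=v-u$ and suppose $\osc_Dw\le\delta^2$. For $\dist(x,\partial D)\ge C\delta$, define
\[
\psi(x):=\min_{y\in D}\bigl\{v(y)-u(x)-Du(x)\cdot(y-x)\bigr\}.
\]
The expression in braces is $w(y)$ plus a term comparable to $|y-x|^2$. Thus $\inf w\le\psi\le w$, and the minimum is attained within $C\delta$ of $x$. The minimizers are the points $y$ with $Du(x)\in\partial v(y)$. For almost every $x$ there is only one, namely $S(x)=Dv^*(Du(x))$, where $v^*$ is the Legendre transform. We call $X(x):=S(x)-x$ the \emph{displacement} of $v$. We have
\begin{equation}\label{eq:disp}
|X|\le C\delta,\qquad \partial v(x)\subset B_{C\delta}(Du(x)),\qquad D\psi=-(D^2u)X.
\end{equation}
The inclusion follows by testing the subgradient inequality at distance $\delta$.

The map $S$ pushes $F\,dx$ to $\nu$, and $FX=-UD\psi$. Hence, for smooth $\zeta$ with compact support at distance at least $C\delta$ from $\partial D$,
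\begin{equation}\label{eq:identity}
\begin{gathered}
\int\zeta\,d(\nu-F)=\int\psi\,L\zeta\,dx+\cR(\zeta),\\
\cR(\zeta):=\int\bigl[\zeta(x+X)-\zeta(x)-D\zeta(x)\cdot X\bigr]F\,dx.
\end{gathered}
\end{equation}

If $D=\R^n$ and $w$ is periodic, then \eqref{eq:identity} holds on $\T$ for all smooth $\zeta$. In that case, with $m:=\|X\|_\infty$,
\begin{equation}\label{eq:wpsi}
\Lip(w)+\Lip(\psi)\le Cm,\qquad 0\le w-\psi\le Cm^2.
\end{equation}
Indeed, every minimizer for $x$ lies within $m$ of $x$, since $\partial v^*$ is the convex hull of limits of gradients. Every $y$ is a minimizer for some $x$: take $Du(x)\in\partial v(y)$. This gives the Lipschitz bounds and $w(y)\le\psi(x)\le\psi(y)+Cm^2$.

\begin{Lemma}\label{lem:energy}
Let $v_0,v_1$ be convex in a ball $B_{4r}$, with measures $\nu_0,\nu_1$ and displacements $X_0,X_1$. Suppose $\osc(v_i-u)\le\delta^2$ and $r\ge C\delta$. Let $f$ differ from $v_1-v_0$ by a constant. Let $\tau\in C_c^\infty(B_{3r})$ satisfy $\tau=1$ on $B_{2r}$ and $|D\tau|\le C/r$. Then
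\[
\Bigl(\fint_{B_r}|X_1-X_0|\Bigr)^2\le\frac C{r^2}\sup_{B_{4r}}f^2+\frac C{r^n}\Bigl|\int\tau^2f\,d(\nu_1-\nu_0)\Bigr|.
\]
The same is true if $u$ is replaced by a quadratic polynomial with Hessian $D^2u(x_0)$, for any $x_0$.
\end{Lemma}

\begin{proof}
After mollifying and adding a small multiple of $|x|^2$, we may take $v_i$ smooth with $D^2v_i>0$. Set
\begin{equation}\label{eq:A}
v_t=(1-t)v_0+tv_1,\qquad V_t=\cof D^2v_t,\qquad A=\int_0^1V_t\,dt.
\end{equation}
Then $\operatorname{div}(ADf)=A:D^2f=\nu_1-\nu_0$. By \eqref{eq:disp},
\begin{equation}\label{eq:trace}
\int_{B_{3r}}\tr V_t\le\int_{B_{3r}}\det(I+D^2v_t)=\bigl|(\mathrm{id}+Dv_t)(B_{3r})\bigr|\le Cr^n.
\end{equation}
Testing the equation with $\tau^2f$ gives
\[
\int_{B_{2r}}ADf\cdot Df\le Cr^{n-2}\sup f^2+2\Bigl|\int\tau^2f\,d(\nu_1-\nu_0)\Bigr|.
\]
For $x\in B_r$, let $S_t(x)\in B_{2r}$ solve $Dv_t(S_t(x))=Du(x)$. Then $\partial_tS_t=-[(D^2v_t)^{-1}Df](S_t)$. Changing variables, and using $|V_tp|^2\le(\tr V_t)\,V_tp\cdot p$, we obtain
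\[
\int_{B_r}|X_1-X_0|F\le\int_0^1\!\!\int_{B_{2r}}|V_tDf|\,dx\,dt\le Cr^{n/2}\Bigl(\int_{B_{2r}}ADf\cdot Df\Bigr)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Green's functions}

For $0<r\le1$ and $x\in\T$, let $G_{r,x}$ be the mean-zero solution of $LG_{r,x}=\eta_r(\cdot-x)-|\T|^{-1}$ on $\T$. The classical Green's function bounds and rescaled Schauder estimates give
\begin{equation}\label{eq:green}
|D_x^jD_y^kG_{r,x}(y)|\le C_{j,k}(r+|x-y|)^{2-n-j-k},
\end{equation}
with a logarithm on the right when $n=2$ and $j=k=0$. Consequently, in all cases,
\begin{equation}\label{eq:greenH}
\frac{|D_y^k(G_{r,x}-G_{r,x'})(y)|}{|x-x'|^{1/4}}\le C_k\sum_{\tilde x\in\{x,x'\}}(r+|\tilde x-y|)^{7/4-n-k}.
\end{equation}
Similarly, for $n\ge3$, $0<s\le1$ and $y\in\R^n$, the solution of $Lh=\eta_s(\cdot-y)$ in $\Omega$ with zero boundary values satisfies
\begin{equation}\label{eq:greenD}
|D^kh(x)|\le C(s+|x-y|)^{2-n-k}\quad\text{on }\overline\Omega,\qquad k=0,1,2.
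\end{equation}

\subsection{Linear statistics of the measure}

For bounded Borel $g$ with compact support, write
\[
I(g):=\int g\,d(\mu_\e-\E\mu_\e),\qquad g^\sharp(x):=\sup\{|g(y)|:|y-x|\le(R_0+3\sqrt n)\e\}.
\]

\begin{Lemma}\label{lem:linear}
\begin{itemize}
\item[(i)] For $t\ge1$, with probability at least $1-Ce^{-t}$,
\[
|I(g)|\le C\bigl((t\e^n)^{1/2}\|g^\sharp\|_{L^2}+t\e^n\|g\|_{L^\infty}\bigr).
\]
\item[(ii)] For smooth $g$ and $k=1,2,3$, we have $|\int g\,d(\E\mu_\e-dx)|\le C\e^k\|(D^kg)^\sharp\|_{L^1}$.
\item[(iii)] For Lipschitz $g$, the number $s^2:=\e^{-n}\Var I(g)$ satisfies
\[
\bigl|s^2-\sigma^2\|g\|_{L^2}^2\bigr|\le C\e\|g^\sharp(Dg)^\sharp\|_{L^1}.
\]
If $s>0$, the distribution function of $\e^{-n/2}I(g)/s$ differs from the standard normal one by at most $C\e^{n/2}s^{-3}\|g^\sharp\|_{L^3}^3$.
\end{itemize}
\end{Lemma}

\begin{proof}
Write $I(g)$ as a sum over the cells $\e Q_z$. By (A2), the terms split into boundedly many independent families. By (A3), Bernstein's inequality \cite[Theorem 2.8.1]{Ver} applies to each family and gives (i).

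A periodic signed measure of mean zero is the divergence of a periodic $L^1$ field of mean zero, namely the gradient of its periodic Newtonian potential. Apply this $k$ times, starting with $\E\mu-dx$, and integrate by parts to get (ii).

For (iii), expand the variance and freeze $g$ on each pair of dependent cells. The last assertion is the Berry--Esseen theorem for finitely dependent fields \cite[Theorem 2.6]{ChS}: a sum of centered variables $Y_z$ with unit total variance has Kolmogorov distance at most $C\sum_z\E|Y_z|^3$ from the normal law.
\end{proof}

We say that an estimate holds \emph{with high probability} if, for each $N$, its constants can be chosen so that it fails with probability at most $C\e^N$. Taking $t=C\lambda$ in (i), we may use polynomially many (in $1/\e$) such estimates at once. For example, with high probability,
\begin{equation}\label{eq:mass}
\mu_\e\bigl(B_r(x)\cap(\Omega+B_{10})\bigr)\le Cr^n\qquad\forall\,x\in\R^n,\ r\ge\e\lambda.
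\end{equation}

\section{Linearization on a torus}

\subsection{A deterministic estimate}

Let $\nu\ge0$ be a measure on $\T$ with $\nu(\T)=\int_\T F$. By \cite[Theorem 1.2]{JLTT1}, there is a convex solution $v$ of $\det D^2v=\nu$ in $\R^n$ with $w=v-u$ periodic, and it is unique up to a constant. We normalize it by $\int_\T\psi=0$. Set
\[
\phi_r(x):=\int_\T G_{r,x}\,d(\nu-F).
\]
Thus $\phi_r=\phi*\eta_r$, where $\phi$ is the mean-zero solution of $L\phi=\nu-F$.

\begin{Proposition}\label{prop:torus}
There exist $\kappa\in(0,\frac12)$ and $C>0$, depending only on the extension $u$, with the following property. If
\[
0<\ell\le\kappa,\qquad\|\nu*\eta_\ell-F\|_\infty\le\kappa,\qquad\|D\phi_\ell\|_\infty\le\ell,
\]
then $\|X\|_\infty+\Lip(w)\le C\ell$, and
\begin{equation}\label{eq:expansion}
|w(x)-\phi_\ell(x)+\cR(G_{\ell,x})|\le C\ell^2\qquad\forall\,x\in\T.
\end{equation}
In particular, $\|w-\phi_\ell\|_\infty\le C\ell^2|\log\ell|$.
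\end{Proposition}

\begin{proof}
By \eqref{eq:identity},
\begin{equation}\label{eq:psir}
\psi*\eta_r(x)=\phi_r(x)-\cR(G_{r,x}).
\end{equation}
Let $m=\|X\|_\infty$. For $m\le r\le1$, \eqref{eq:green} gives $|\cR(D_xG_{r,x})|\le Cm^2/r$. Since $\phi_r*\eta_\ell=\phi_\ell*\eta_r$, it follows that
\begin{equation}\label{eq:coarse}
\|D\psi*\eta_r*\eta_\ell\|_\infty\le\ell+Cm^2/r.
\end{equation}

Suppose that no choice of $\kappa,C$ gives $m\le C\ell$. Then there are examples with $\kappa_j\to0$ and $m_j/\ell_j\to\infty$. We have $\nu_j\rightharpoonup F$. The functions $w_j$ are periodic and uniformly semiconvex, so compactness and uniqueness give $\osc w_j\to0$. By \eqref{eq:disp}, $m_j\to0$.

Choose $x_j\to x_\infty$ in $\T$ with $|X_j(x_j)|\ge m_j/2$. Put $A_0=D^2u(x_\infty)$ and
\[
\tilde v_j(y):=m_j^{-2}\bigl[v_j(x_j+m_jy)-v_j(x_j)-m_jDu(x_j)\cdot y\bigr].
\]
By \eqref{eq:wpsi}, a subsequence converges locally uniformly to a convex function $\tilde v$ on $\R^n$ with $|D\tilde v-A_0y|\le C$. The measure of $\tilde v_j$, mollified at scale $\ell_j/m_j\to0$, converges locally uniformly to $\det A_0$. Therefore $\det D^2\tilde v=\det A_0$. By the J\"orgens--Calabi--Pogorelov theorem for Alexandrov solutions (see \cite{CL03,Fig}), $\tilde v$ is a quadratic polynomial. Hence $D\tilde v=A_0y+b$ for a constant vector $b$.

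As $\tilde v$ is differentiable, the subgradients of $\tilde v_j$ converge locally uniformly. Recall that $Du(x)\in\partial v_j(S_j(x))$. So, for each fixed $R$ and uniformly for $x\in B_{2Rm_j}(x_j)$ at which $S_j$ is defined,
\[
m_j^{-1}D\psi_j(x)=m_j^{-1}\bigl[Du(x)-Du(S_j(x))\bigr]+O(m_j)\longrightarrow b.
\]
At $x=x_j$ this gives $|b|\ge c$. On the other hand, \eqref{eq:coarse} with $r=Rm_j$ gives $|b|\le C/R$. This is impossible for large $R$.

Thus $m\le C\ell$. The remaining assertions follow from \eqref{eq:wpsi}, \eqref{eq:psir} and \eqref{eq:green}.
\end{proof}

\subsection{The random problem on the torus}\label{sec:randomtorus}

Fix $\chi\in C_c^\infty(\Omega+B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $\overline\Omega$. Fix a smooth probability density $\vartheta$ on $\T$ which vanishes on $\Omega+B_1$. For $a\in C_c^\infty(\Omega+B_1)$, define a signed measure of mass zero on $\T$, and its potential, by
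\[
\gamma[a]:=\int a\,d(\mu_\e-dx),\qquad\xi[a]:=a(\mu_\e-dx)-\gamma[a]\vartheta,\qquad\phi_\ell[a](x):=\int G_{\ell,x}\,d\xi[a].
\]
For a constant $K\ge1$ to be chosen, we take
\[
\ell:=K\e\lambda^{1/n}\quad(n\ge3),\qquad\ell:=K\e\lambda\quad(n=2).
\]

\begin{Lemma}\label{lem:potential}
With high probability, and with $C$ independent of $K$,
\begin{equation}\label{eq:hyp}
|\gamma[a]|\le C(\e^{n/2}\lambda^{1/2}+\e^2),\qquad\|\xi[a]*\eta_\ell\|_\infty\le\frac CK,\qquad\|D\phi_\ell[a]\|_\infty\le\frac{C\ell}K.
\end{equation}
If $n\ge4$, then with high probability, and with $C$ depending on $K$,
\begin{equation}\label{eq:phi4}
\|\phi_\ell[a]\|_\infty\le C\omega_n(\e),\qquad\osc_{B_r(x)}\phi_\ell[a]\le C\ell^2(r/\ell)^{1/4}\quad\forall\,x,\ \forall\,r\ge\ell.
\end{equation}
If $n\le3$, then $\E\|\e^{-n/2}\phi_\ell[a]\|_{C^{1/5}(\T)}^p\le C_p$ for every $p<\infty$.
\end{Lemma}

\begin{proof}
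The bound for $\gamma[a]$ is immediate from Lemma~\ref{lem:linear}. Next,
\[
\int\zeta\,d\xi[a]=\int g\,d(\mu_\e-dx),\qquad g:=a\Bigl(\zeta-\int\zeta\vartheta\Bigr).
\]
By \eqref{eq:green} and \eqref{eq:greenH}, we have the following bounds, up to constants:
\[
\begin{array}{l|l|l|l}
\zeta&\|g^\sharp\|_{L^2}&\|g\|_{L^\infty}&\e^k\|(D^kg)^\sharp\|_{L^1}\\ \hline
\eta_\ell(\cdot-x)&\ell^{-n/2}&\ell^{-n}&\e/\ell\\
D_xG_{\ell,x}&\ell^{1-n/2}\ \ (\lambda^{1/2}\text{ if }n=2)&\ell^{1-n}&\e^2/\ell\\
G_{\ell,x},\ n\ge4&\ell^{2-n/2}\ \ (\lambda^{1/2}\text{ if }n=4)&\ell^{2-n}&\e^3/\ell\\
(G_{\ell,x}-G_{\ell,x'})/|x-x'|^{1/4}&\ell^{7/4-n/2}\ \ (1\text{ if }n\le3)&\ell^{7/4-n}&\e^2\ell^{-1/4}
\end{array}
\]
Apply Lemma~\ref{lem:linear}(i) and (ii) with $t=C\lambda$, noting that $\lambda\e^n\le(\ell/K)^n$. This gives \eqref{eq:hyp} and \eqref{eq:phi4} at all points of a grid of mesh $\e^C$. By \eqref{eq:mass}, the functions involved have Lipschitz constants bounded by a fixed power of $1/\e$, so the bounds hold everywhere.

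For $n\le3$, the last row and Lemma~\ref{lem:linear} give
\[
\|\phi_\ell[a](x)-\phi_\ell[a](x')\|_{L^p(\P)}\le C_p\e^{n/2}|x-x'|^{1/4}.
\]
Since $\phi_\ell[a]$ has mean zero, Kolmogorov's criterion finishes the proof.
\end{proof}

From now on, let
\[
\nu:=F+\xi[\chi F]=\chi F\mu_\e+(1-\chi)F-\gamma[\chi F]\vartheta,\qquad\phi_\ell=\phi_\ell[\chi F].
\]
Given $N$, we fix $K$ so large that $\|\nu*\eta_\ell-F\|_\infty\le\kappa/2$ and $\|D\phi_\ell\|_\infty\le\ell/2$ on the event \eqref{eq:hyp}. On that event $\nu\ge0$, and Proposition~\ref{prop:torus} applies. Since $\nu=F\mu_\e$ in $\Omega$, the comparison principle gives
\begin{equation}\label{eq:compare}
\|u^\e-u\|_{L^\infty(\Omega)}\le2\|w\|_\infty\le2\|\phi_\ell\|_\infty+C\ell^2\lambda.
\end{equation}
For every realization, \eqref{eq:tv} gives
\begin{equation}\label{eq:crude}
\|u^\e-u\|_{L^\infty(\Omega)}\le C+C\mu_\e(\Omega)^{1/n}.
\end{equation}
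All moments of the right-hand side are bounded uniformly in $\e\le\frac12$. Hence, in proving \eqref{eq:upper}, we may discard events of probability $C\e^N$ with $N$ large, and we may take $\e$ small.

For $n\le3$ we have $\ell^2\lambda=o(\e^{n/2})$. So \eqref{eq:compare} and Lemma~\ref{lem:potential} prove \eqref{eq:upper} in these dimensions.

\section{Sharp rates in dimensions four and higher}

In this section $n\ge4$ and $\delta:=\e\lambda$. With high probability, \eqref{eq:phi4} and \eqref{eq:compare} give
\begin{equation}\label{eq:delta}
\|u^\e-u\|_{L^\infty(\Omega)}\le2\|w\|_\infty\le\delta^2.
\end{equation}
By \eqref{eq:greenH}, we have $|\cR(G_{\ell,x}-G_{\ell,x'})|\le C\ell^{7/4}|x-x'|^{1/4}$. Together with \eqref{eq:expansion} and \eqref{eq:phi4}, this yields
\begin{equation}\label{eq:oscw}
\osc_{B_r(x)}w\le C\ell^2(r/\ell)^{1/4}\qquad\forall\,x,\ \forall\,r\ge\ell.
\end{equation}

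\subsection{Estimates for the quadratic remainder}

We first improve the bound $|X|\le C\ell$ on average.

\begin{Lemma}\label{lem:average}
With high probability, for all $x$ and all $r\ge\ell$,
\[
\fint_{B_r(x)}|X|^2\le C\ell^2\bigl((\ell/r)^{1/4}+\lambda^{-1/(4n)}\bigr).
\]
\end{Lemma}

\begin{proof}
Write $r=t\ell$. Since $|X|\le C\ell$, a covering argument reduces the claim to
\begin{equation}\label{eq:L1}
\fint_{B_r(x)}|X|\le C\ell t^{-1/4}
\end{equation}
for dyadic $t\in[C,\lambda^{1/n}]$ and $x$ in a grid of mesh $\e$.

Let $k=\lceil t^{1/2}\rceil$, so that $k\e\le2\ell t^{-1/2}$. Consider the cubes $P=k\e Q_z$ which meet $B_{4r}(x)$. There are at most $J=C(r/k\e)^n$ of them, and $\E\mu_\e(P)=|P|$. Apply Lemma~\ref{lem:linear}(i), with parameter $J+C\lambda$, to each of the at most $2^J$ functions $\sum_P\pm\mathbf1_P$. With high probability,
\[
\sum_P\bigl|\mu_\e(P)-|P|\bigr|\le Cr^n(k^{-n/2}+t^{-n/2})\le Cr^n/t.
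\]

We use Lemma~\ref{lem:energy} with $v_0=u$, $v_1=v$ and $f=w-w(x)$. This is allowed by \eqref{eq:oscw}, since $t\ge C$. The function $\tau^2f\chi F$ is bounded by $C\ell^2t^{1/4}$ and has Lipschitz constant at most $C\ell$. Freezing it on each $P$, and using $|\gamma[\chi F]|\le\e$, we get
\[
r^{-n}\Bigl|\int\tau^2f\,d(\nu-F)\Bigr|\le C\ell k\e+C\ell^2t^{1/4}(t^{-1}+\e)\le C\ell^2t^{-1/2}.
\]
Also $r^{-2}\sup f^2\le C\ell^2t^{-3/2}$. This proves \eqref{eq:L1}.
\end{proof}

An \emph{$r$-bump} at $x_0$ is a function $\zeta\in C_c^\infty(B_r(x_0))$ with $|D^k\zeta|\le r^{2-n-k}$ for $k=2,3$. The next lemma expresses the cancellation due to stationarity.

\begin{Lemma}\label{lem:cancel}
Let $\e\lambda^{10n}\le r\le\lambda^{-10n}$, and let $\zeta$ be a deterministic $r$-bump at $x_0$. With high probability, the following holds. For every convex function $v$ on $B_{2r}(x_0)$ with $\det D^2v=\nu$ and $|v-u|\le\delta^2$, the remainder in \eqref{eq:identity} satisfies
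\[
|\cR(\zeta)|\le C\e^2\lambda^{-2}.
\]
The constants do not depend on $r,x_0,\zeta$.
\end{Lemma}

\begin{proof}
\textbf{Step 1.} We freeze the data at $x_0$. Set
\[
A_0=D^2u(x_0),\qquad\nu_0=F(x_0)\bigl[\chi(x_0)\mu_\e+(1-\chi(x_0))\,dx\bigr],\qquad s=\lceil\lambda^5\rceil\e.
\]
Consider the cubes $P=sQ_z$ which meet $B_{r+s}(x_0)$. Let $x_P$ be the center of $P$, and put
\[
B_P=B_{4ns}(x_P),\qquad q_P(x)=\tfrac12A_0(x-x_P)\cdot(x-x_P).
\]
Let $v_P$ solve $\det D^2v_P=\nu_0$ in $B_P$, with $v_P=q_P$ on $\partial B_P$. If $\|v_P-q_P\|_\infty\le C_1\delta^2$, let $X_P$ be the displacement of $v_P$ relative to $q_P$, and set $M_P=\fint_PX_P\otimes X_P$. Otherwise set $M_P=0$. The constant $C_1$ is fixed in Step 2.

The matrices $M_P$ are bounded by $C\delta^2$. They are identically distributed by (A1), and they split into boundedly many independent families by (A2). Since $\int D^2\zeta=0$, we have $|\sum_P|P|D^2\zeta(x_P)|\le Cs/r$. Hoeffding's inequality therefore gives, with high probability,
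\begin{equation}\label{eq:hoeffding}
\Bigl|\sum_P|P|\,D^2\zeta(x_P):M_P\Bigr|\le C\delta^2\bigl(s/r+\lambda^{1/2}(s/r)^{n/2}\bigr)\le C\delta^2\lambda^{-4}.
\end{equation}

\smallskip
\noindent\textbf{Step 2.} We compare $v$ with $v_P$. Let $\tilde v$ be $v$ minus the tangent plane of $u$ at $x_P$. On $B_P$,
\[
|\tilde v-q_P|\le\delta^2+Crs^2\le C\delta^2.
\]
By \eqref{eq:mass} and \eqref{eq:hyp}, $|\nu-\nu_0|(B_P)\le Crs^n$. Then \eqref{eq:tv} gives
\[
\|\tilde v-v_P\|_{L^\infty(B_P)}\le C\delta^2+Cs^2r^{1/n}\le C\delta^2.
\]
So no truncation occurs if $C_1$ is large. Let $\tilde X$ be the displacement of $\tilde v$ relative to $q_P$. By Lemma~\ref{lem:energy},
\[
\fint_P|\tilde X-X_P|\le C(\delta^4/s^2+\delta^2r)^{1/2}\le C\delta\lambda^{-4}.
\]
The displacement of $v$ relative to $u$ is
\[
X(x)=\tilde X(Tx)+Tx-x,\qquad Tx:=x_P+A_0^{-1}\bigl(Du(x)-Du(x_P)\bigr).
\]
On $P$ we have $|DT-I|\le Cr$ and $|Tx-x|\le Crs$. All displacements are bounded by $C\delta$, so a change of variables gives
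\begin{equation}\label{eq:MP}
\Bigl|\fint_PX\otimes X-M_P\Bigr|\le C\delta^2\lambda^{-4}.
\end{equation}
Finally, by Taylor's formula,
\[
\cR(\zeta)=\frac{F(x_0)}2\sum_P|P|\,D^2\zeta(x_P):\fint_PX\otimes X+O\bigl(\delta^2(s/r+r)\bigr).
\]
Since $\sum_P|P||D^2\zeta(x_P)|\le C$, the lemma follows from \eqref{eq:hoeffding} and \eqref{eq:MP}.
\end{proof}

\subsection{Proof of the upper bound}

\begin{proof}[Proof of \eqref{eq:upper} for $n\ge4$]
Let $x$ belong to a grid of mesh $\e$ in $\T$. By \eqref{eq:green} and a dyadic partition of unity,
\[
G_{\ell,x}=\zeta_\infty+C\sum_{j\ge0,\ 2^j\ell\le1}\zeta_j,
\]
where $\zeta_j$ is a $2^j\ell$-bump at $x$ and $\|\zeta_\infty\|_{C^2}\le C$. Clearly $|\cR(\zeta_\infty)|\le C\ell^2$.

At most $C\lambda$ of the radii $2^j\ell$ lie in $[\e\lambda^{10n},\lambda^{-10n}]$. By Lemma~\ref{lem:cancel}, these contribute at most $C\e^2$ to $\cR(G_{\ell,x})$. There are at most $C\log\lambda$ other radii. By Lemma~\ref{lem:average}, they contribute at most
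\[
C\ell^2\Bigl(\sum_{j\ge0}2^{-j/4}+\lambda^{-1/(4n)}\log\lambda\Bigr)\le C\ell^2.
\]
Hence, with high probability, \eqref{eq:expansion} and \eqref{eq:phi4} give $|w|\le C\omega_n(\e)$ on the grid. Since $\Lip(w)\le C\ell$, the bound holds on $\T$. We conclude by \eqref{eq:compare} and \eqref{eq:crude}.
\end{proof}

\subsection{Proof of the lower bound}

\begin{proof}[Proof of \eqref{eq:lower} for $n\ge4$]
Let $W=\|u^\e-u\|_{L^\infty(\Omega)}$. We show that $W\ge c\,\omega_n(\e)$ with probability tending to one. Here constants may depend on the law of $\mu$. We apply \eqref{eq:identity} to $v=u^\e$, for which $|\psi|\le W$ and $|X|\le CW^{1/2}$. The points $x_i$ below are chosen in a fixed ball compactly contained in $\Omega$.

\smallskip
\noindent\emph{The case $n=4$.} Put $r_1=\e^{2/3}$ and $r_2=\e^{1/2}$. Choose at least $c\e^{-2}$ points $x_i$ at mutual distance at least $3r_2$. With $\tau\in C_c^\infty(B_1)$ equal to one on $B_{1/2}$, set
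\[
\zeta_i(x):=\frac{\tau((x-x_i)/r_2)}{r_1^2+D^2u(x_i)(x-x_i)\cdot(x-x_i)}.
\]
In $\R^4$ we have $\Delta(r_1^2+|x|^2)^{-1}=-8r_1^2(r_1^2+|x|^2)^{-3}$. Freezing the coefficients at $x_i$, we deduce $\|L\zeta_i\|_{L^1}\le C$. Each $\zeta_i$ is a sum of at most $C\lambda$ bounded multiples of bumps with radii in $[r_1,2r_2]$. By \eqref{eq:identity}, \eqref{eq:delta}, Lemma~\ref{lem:cancel} and Lemma~\ref{lem:linear}(ii) with $k=3$, we have with high probability
\[
\max_i|I(\zeta_iF)|\le CW+C\e^2.
\]
The variables $I(\zeta_iF)$ are independent. By Lemma~\ref{lem:linear}(iii), their variances are comparable to $\e^4\lambda$, and the error in their normal approximation is at most $C\e^2r_1^{-2}=C\e^{2/3}$. Thus each exceeds $\lambda^{1/2}$ standard deviations with probability at least $c\lambda^{-1/2}\e^{1/2}-C\e^{2/3}\ge\e$. With probability tending to one, at least one of them does so, and then $W\ge c\e^2\lambda$.

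\smallskip
\noindent\emph{The case $n\ge5$.} Put $k=\lfloor(c_0\lambda)^{1/n}\rfloor$ and $r=k\e$. Choose at least $\e^{-1}$ points $x_i$ at mutual distance at least $3r$. Set
\[
\zeta_i=\eta((\cdot-x_i)/r),\qquad Y_i=\e^{-n}\int\zeta_iF\,d(\mu_\e-dx).
\]
The $Y_i$ are independent. We claim that, with $c,C$ independent of $c_0$,
\begin{equation}\label{eq:ldp}
\P(Y_i\ge ck^n)\ge e^{-Ck^n}.
\end{equation}

Fix an integer $J\ge R_0+1$, and let $\Xi$ be the conditional expectation of $\sum_{|z|_\infty\le J}(\mu(Q_z)-1)$ given $\mu|_{Q_0}$. Then $\E\Xi=0$ and $\E[\Xi\,\mu(Q_0)]=\sigma^2>0$. So $\mathcal A_0=\{\Xi>0\}$ has positive probability, and $\theta:=\E[\Xi\mid\mathcal A_0]>0$. Let $\mathcal A$ be the intersection of the translated events $\mathcal A_{z'}$ over all $z'\in4J\Z^n$ with $|\e z'-x_i|\le2r$. By (A2), $\P(\mathcal A)\ge e^{-Ck^n}$.

Again by (A2), if $|z-z'|_\infty\le J$ for one of these $z'$, then $\mu|_{Q_z}$ has the same law given $\mathcal A$ as given $\mathcal A_{z'}$. The remaining cells are independent of $\mathcal A$. Since $\zeta_iF$ varies by $O(1/k)$ on each such block or cell,
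\[
\E[Y_i\mid\mathcal A]=\theta\sum_{z'}(\zeta_iF)(\e z')+O(k^{n-1})\ge2ck^n.
\]
It follows that $ck^n\P(\mathcal A)\le\|Y_i\|_{L^2(\P)}\,\P(Y_i\ge ck^n)^{1/2}$. As $\|Y_i\|_{L^2(\P)}\le Ck^n$, this proves \eqref{eq:ldp}.

For small $c_0$, the right-hand side of \eqref{eq:ldp} is at least $\e^{1/2}$. Thus, with probability tending to one, $Y_i\ge ck^n$ for some $i$. If $W\le r^2$, then \eqref{eq:identity} gives $cr^n\le\e^nY_i\le CWr^{n-2}$. In either case $W\ge cr^2\ge c\e^2\lambda^{2/n}$.
\end{proof}

The case $n\le3$ of \eqref{eq:lower} is proved in the next subsection.

\section{Gaussian fluctuations}

\subsection{Dimensions two and three}

\begin{proof}[Proof of Theorem~\ref{thm:clt} and of \eqref{eq:lower} for $n\le3$]
Let $\Phi_\e=\e^{-n/2}\phi_\ell$. By Lemma~\ref{lem:potential}, this family is tight in $C(\T)$. Let $\mathcal H$ denote the $L$-harmonic extension from $\partial\Omega$ to $\overline\Omega$.

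\smallskip
\noindent\textbf{Step 1.} We show that
\begin{equation}\label{eq:pathwise}
\bigl\|\e^{-n/2}(u^\e-u)-(\Phi_\e-\mathcal H\Phi_\e)\bigr\|_{L^\infty(\Omega)}\to0\quad\text{in probability}.
\end{equation}
Fix $\theta>0$. By tightness, there is a finite family of functions $b\in C^\infty(\T)$ with $Lb=0$ in $\Omega$ which has the following property. For every small $\e$, with probability at least $1-\theta$, one of them satisfies $|\Phi_\e+b|\le\theta$ on $\partial\Omega$.

For each $b$ in the family, set
\[
F_b=F+\e^{n/2}Lb,\qquad\nu_b=F_b+\xi[\chi F_b].
\]
The measure $\nu_b$ has the same total mass as $F$, and it equals $F\mu_\e$ in $\Omega$. Up to a constant, its mollified linear potential is
\[
\phi_\ell+\e^{n/2}b*\eta_\ell+\e^{n/2}\phi_\ell[\chi Lb].
\]
By Lemma~\ref{lem:potential} and $\e^{n/2}=o(\ell)$, with probability tending to one, $\nu_b$ is nonnegative and satisfies the hypotheses of Proposition~\ref{prop:torus}. We obtain a convex function $v_b$ with $\det D^2v_b=\nu_b$ and
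\[
\|\e^{-n/2}(v_b-u)-\Phi_\e-b\|_\infty\to0\quad\text{in probability}.
\]
Suppose $|\Phi_\e+b|\le\theta$ on $\partial\Omega$. The comparison principle gives $|u^\e-v_b|\le(\theta+o(1))\e^{n/2}$ in $\Omega$, and the maximum principle gives $|b+\mathcal H\Phi_\e|\le\theta$ in $\Omega$. Since $\theta$ is arbitrary, \eqref{eq:pathwise} follows.

\smallskip
\noindent\textbf{Step 2.} Let $\Phi$ be a subsequential limit in law of the tight family $\Phi_\e-\mathcal H\Phi_\e$. It is continuous and vanishes on $\partial\Omega$. For $\zeta\in C_c^\infty(\Omega)$, apply \eqref{eq:identity} to the torus solution of Section~\ref{sec:randomtorus}. With high probability,
\[
\int_\Omega(\Phi_\e-\mathcal H\Phi_\e)L\zeta=\int_\Omega\Phi_\e L\zeta=\e^{-n/2}\int\zeta F\,d(\mu_\e-dx)+O(\e^{-n/2}\ell^2\lambda).
\]
By Lemma~\ref{lem:linear}(ii) and (iii), $\int\Phi L\zeta$ is a centered Gaussian of variance $\sigma^2\int F^2\zeta^2$.

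Now take $\zeta=\tau_jh$, where $\tau_j$ is a standard cutoff removing a boundary layer of width $1/j$. Since $h=0$ on $\partial\Omega$, the functions $L(\tau_jh)-g$ are bounded in $L^1$ and supported in these layers. Hence $\int\Phi L(\tau_jh)\to\int g\Phi$. This determines the law of $\Phi$ and proves (i).

By \eqref{eq:upper}, the norms $\e^{-n/2}\|u^\e-u\|_\infty$ are uniformly integrable. Therefore $\e^{-n/2}\int g(\E u^\e-u)\to0$, which gives the first assertion of the theorem. Also $\e^{-n/2}\E\|u^\e-u\|_\infty\to\E\|\Phi\|_\infty$, which is positive when $\sigma>0$.
\end{proof}

\subsection{Dimensions four and higher}

We need the following deterministic estimate, whose proof is postponed to Section~\ref{sec:holder}.

\begin{Proposition}\label{prop:holder}
Let $v_0,v_1\in C(\overline\Omega)$ be convex and equal to $\varphi$ on $\partial\Omega$, with measures $\nu_0,\nu_1$. Suppose that, for $i=0,1$,
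\[
\|v_i-u\|_{L^\infty(\Omega)}\le\delta^2,\qquad\nu_i(B_r(x)\cap\Omega)\le C_1r^n\quad\forall\,x\in\R^n,\ r\ge\delta.
\]
Extend $f=v_1-v_0$ by zero to $\R^n$. If $\nu_0=\nu_1$ in $B_R(x_0)\cap\Omega$, then
\[
\osc_{B_r(x_0)}f\le C(r/R)^\beta\sup_{B_R(x_0)}|f|\qquad\forall\,\delta\le r\le R.
\]
Here $\beta\in(0,1/n]$ and $C$ depend only on $n$, $C_1$ and the bounds for $D^2u$.
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{thm:clt} for $n\ge4$]
Let $\delta=\e\lambda$. In this proof $w=u^\e-u$, extended by zero outside $\Omega$, and $\sd$ denotes the standard deviation. Let $\mathcal G$ be the event that $\|w\|_\infty\le\delta^2$ and that $\mu_\e(B_r(x)\cap\Omega)\le Cr^n$ for all $x$ and $r\ge\delta$. It depends only on $\mu_\e|_\Omega$. By \eqref{eq:mass} and \eqref{eq:delta}, we may arrange that $\P(\mathcal G^c)\le C\e^{8n}$.

For $h\in C^\infty(\overline\Omega)$ vanishing on $\partial\Omega$, put
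\[
\cN(h):=\int_\Omega hF\,d(\mu_\e-dx)-\int_\Omega w\,Lh\,dx.
\]
For $\delta\le s\le1$, put
\[
\Sigma(s):=\sup_{y\in\R^n}\sd\bigl(w*\eta_s(y)\bigr),\qquad e(s):=\e^{n/2}s^{2-n/2},\qquad\Theta:=\sup_{\delta\le s\le1}\frac{\Sigma(s)}{e(s)}.
\]
By \eqref{eq:upper}, $\Sigma(s)\le C\delta^2$, so $\Theta$ is finite. The main step is to prove that, if $h$ satisfies the bounds \eqref{eq:greenD} for some $y$ and some $s\in[\delta,1]$, then
\begin{equation}\label{eq:key}
\sd\cN(h)\le C\lambda^{5n}(1+\Theta)(\delta/s)^\beta e(s).
\end{equation}

\smallskip
\noindent\textbf{Step 1.} We split $\cN(h)$ into local pieces. Take a smooth partition of unity $\{\theta_i\}_{i\ge0}$ on $\overline\Omega$ with $|D^k\theta_i|\le C\delta^{-k}$. We require that $\theta_0$ vanish within distance $C_2\delta$ of $\partial\Omega$, for a large constant $C_2$. Each other $\theta_i$ is supported in a ball $B_{C\delta}(x_i)$, where the points $x_i\in\partial\Omega$ are $\delta$-separated. The \emph{boundary pieces} are $\cN_i=\cN(\theta_ih)$, $i\ge1$.

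On $\mathcal G$, the identity \eqref{eq:identity} for $v=u^\e$ gives
\[
\cN(\theta_0h)=\cR(\theta_0h)+\int(\psi-w)L(\theta_0h).
\]
We split both integrals on the right over a grid of cubes of side $\delta$. The resulting \emph{interior pieces} are also denoted by $\cN_i$, and the centers of their cubes by $x_i$. We set all pieces equal to zero off $\mathcal G$. By \eqref{eq:crude} and $\|h\|_{C^2}\le C\delta^{-n}$,
\begin{equation}\label{eq:bad}
\Bigl\|\cN(h)-\sum_i\cN_i\Bigr\|_{L^2(\P)}\le C\e^n.
\end{equation}

Define
\[
H_i:=\begin{cases}\delta^{-1}(s+|x_i-y|)^{1-n},&\dist(x_i,\partial\Omega)\le C\delta,\\(s+|x_i-y|)^{-n},&\text{otherwise}.\end{cases}
\]
As $h$ vanishes on $\partial\Omega$, the Hessian of the test function in the $i$th piece is at most $CH_i$ near $x_i$. In a boundary piece, the test function itself is at most $C\delta^2H_i$. Hence
\begin{equation}\label{eq:size}
|\cN_i|\le C\delta^{n+2}H_i.
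\end{equation}

Next consider two realizations $\mu,\mu'$ in $\mathcal G$ such that $\mu_\e=\mu'_\e$ in $B_{C\delta}(x_i)$. Use primes for the objects associated with $\mu'$, and let $f=w'-w$. We claim that
\begin{equation}\label{eq:sens}
|\cN_i-\cN_i'|\le C\delta^nH_i\osc_{B_{C\delta}(x_i)}f.
\end{equation}
For a boundary piece, $\cN_i-\cN_i'=\int fL(\theta_ih)$ and $f(x_i)=0$, so the claim is clear. For an interior piece, the integrand of $\cR$ changes by at most $C\delta H_i|X-X'|$. By Lemma~\ref{lem:energy} at scale $C\delta$, the average of $|X-X'|$ over the cube is at most $C\delta^{-1}\osc f$. Finally, the definition of $\psi$ gives $f(S'(x))\le\psi'(x)-\psi(x)\le f(S(x))$. Thus $\psi-w$ changes by at most $\osc f$, and \eqref{eq:sens} follows.

\smallskip
\noindent\textbf{Step 2.} We estimate the influence of the measure far from $x_i$. For $R_1:=\delta\lambda^3\le R\le C$, let $\cN_{i,R}$ be the conditional expectation of $\cN_i$ given $\mu_\e|_{B_R(x_i)}$. Let $\mu'$ be a conditionally independent copy of $\mu$ given this restriction. Then $\mu'$ has the law of $\mu$, the two rescaled measures agree in $B_R(x_i)$, and
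\[
\|\cN_i-\cN_{i,R}\|_{L^2(\P)}\le\|\cN_i-\cN_i'\|_{L^2(\P)}.
\]

Suppose both realizations are in $\mathcal G$. Set
\[
r=R\lambda^{-3},\qquad J=\lceil\lambda^2\rceil,\qquad M_j=\sup\{|f(x)|:|x-x_i|<R/2+jR/(2J)\}.
\]
Let $\mathcal Y$ be a deterministic $r$-net of $B_R(x_i)$ with at most $C\lambda^{3n}$ points. Apply Proposition~\ref{prop:holder} with radii $2r$ and $R/(2J)$. For $0\le j<J$, it gives
\[
M_j\le\max_{y'\in\mathcal Y}|f*\eta_r(y')|+C\lambda^{-\beta}M_{j+1}.
\]
Since $M_J\le2\delta^2$, iteration yields
\[
M_0\le2\sum_{y'\in\mathcal Y}|f*\eta_r(y')|+2^{-J}.
\]
The functions $w$ and $w'$ have the same law, so $\|f*\eta_r(y')\|_{L^2(\P)}\le2\Sigma(r)\le2\Theta\lambda^{3n/2}e(R)$. By Proposition~\ref{prop:holder} again, the oscillation in \eqref{eq:sens} is at most $C(\delta/R)^\beta M_0$. Using \eqref{eq:size} when one of the realizations is outside $\mathcal G$, we conclude that
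\begin{equation}\label{eq:influence}
\|\cN_i-\cN_{i,R}\|_{L^2(\P)}\le C\delta^nH_i\bigl(\lambda^{9n/2}\Theta(\delta/R)^\beta e(R)+\e^{4n}\bigr).
\end{equation}

\smallskip
\noindent\textbf{Step 3.} We sum over the pieces and the scales. For $R>2\operatorname{diam}\Omega$ we have $\cN_{i,R}=\cN_i$. Hence
\[
\sum_i\cN_i=\sum_i\cN_{i,R_1}+\sum_R\sum_i(\cN_{i,2R}-\cN_{i,R}),
\]
where $R$ runs over the dyadic multiples of $R_1$ up to a constant.

Group the points $x_i$ by the cubes $Q$ of a grid of side $R$, and let $b_Q=\delta^n\sum_{x_i\in Q}H_i$. Then $\sum_Qb_Q\le C\lambda$. For $R\le s$, we also have $b_Q\le C(R/s)^{n-1}$. Thus
\[
\Bigl(\sum_Qb_Q^2\Bigr)^{1/2}\le C\lambda\min\{1,(R/s)^{(n-1)/2}\}.
\]
By (A2), each group of increments at scale $R$ is independent of all but boundedly many other groups. The same is true for the first sum at scale $R_1$. Using \eqref{eq:bad}, \eqref{eq:size} and \eqref{eq:influence}, we obtain
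\[
\sd\cN(h)\le C\lambda\delta^2\Bigl(\frac{R_1}s\Bigr)^{\frac{n-1}2}+C\lambda^{5n}\Theta\sum_R\Bigl(\frac\delta R\Bigr)^\beta e(R)\min\Bigl\{1,\Bigl(\frac Rs\Bigr)^{\frac{n-1}2}\Bigr\}+C\e^n.
\]
The summand is proportional to $R^{3/2-\beta}$ for $R\le s$, and to $R^{2-n/2-\beta}$ for $R\ge s$. So the sum is at most $C(\delta/s)^\beta e(s)$. The first term is at most $C\lambda^{5n}(\e/s)^{3/2}e(s)$. This proves \eqref{eq:key}.

\smallskip
\noindent\textbf{Step 4.} Let $h$ solve $Lh=\eta_s(\cdot-y)$ with zero boundary values. Then
\[
w*\eta_s(y)=\int_\Omega hF\,d(\mu_\e-dx)-\cN(h).
\]
By Lemma~\ref{lem:linear} and \eqref{eq:greenD}, the first term has standard deviation at most $C\lambda^{1/2}e(s)$. Therefore
\[
\frac{\Sigma(s)}{e(s)}\le C\lambda^{1/2}+C\lambda^{5n}(1+\Theta)(\delta/s)^\beta.
\]
For $s\ge\delta\lambda^{6n/\beta}$, the last term is at most $(1+\Theta)/2$. For smaller $s$, the bound $\Sigma(s)\le C\delta^2$ gives $\Sigma(s)/e(s)\le\lambda^C$. Hence $\Theta\le\lambda^C$.

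Finally, let $h$ be as in the theorem, so that $\|h\|_{C^2}\le C\|g\|_{C^1}$. Then \eqref{eq:key} with $s=1$ gives
\[
\sd\cN(h)\le C\lambda^C\e^{n/2+\beta}\|g\|_{C^1},
\]
which implies (ii) for small $\e$. For the other values of $\e$, use \eqref{eq:crude}. The Gaussian limit follows from Lemma~\ref{lem:linear}(iii), applied to the Lipschitz function $hF\mathbf1_\Omega$.
\end{proof}

\subsection{The H\"older estimate for differences of solutions}\label{sec:holder}

\begin{proof}[Proof of Proposition~\ref{prop:holder}]
Replace $\nu_i$ by $\nu_i*\eta_t+t$, solve the Dirichlet problems, and let $t\to0$. By \cite{CNS} and weak stability, we may thus assume that $v_i\in C^\infty(\overline\Omega)$ and $D^2v_i>0$, at the cost of replacing $\delta^2$ by $2\delta^2$ and enlarging $C_1$.

\smallskip
\noindent\textbf{Step 1.} We prove an interior oscillation estimate. There are constants $\Gamma>4$ and $\theta<1$ such that
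\begin{equation}\label{eq:decay}
\osc_{B_r}f\le\theta\osc_{B_{\Gamma r}}f
\end{equation}
for concentric balls with $B_{\Gamma r}\subset\Omega\cap B_R(x_0)$ and $r\ge C\delta$.

Use the notation \eqref{eq:A}, and put $\bar v=v_{1/2}$, $V=V_{1/2}$ and $\rho=\det D^2\bar v$. For a unit vector $p$, the number $(\cof B)p\cdot p$ is the determinant of $B$ restricted to $p^\perp$. So the cofactor map is monotone on positive matrices. Since $D^2v_t\le2D^2\bar v$ for all $t$, and $D^2v_t\ge\frac12D^2\bar v$ for $t\in[\frac14,\frac34]$, we get
\[
cV\le A\le CV,\qquad\det A\ge c\rho^{n-1},\qquad A:D^2\bar v\le C\rho.
\]
By \eqref{eq:disp}, $\int_{B_r}\rho\ge cr^n$. Moreover, we can fix $\Gamma$ so that there is a ball $B'$ of radius $Cr$ with
\[
D\bar v(B_{2r})\subset B'\subset D\bar v(B_{\Gamma r/2}).
\]

We may assume that $f$ is not constant on $B_{\Gamma r}$. Rescale $f$ or $-f$ to a function $g$ with infimum $0$ and supremum $1$ on $B_{\Gamma r}$. Choose the sign so that $\{g\ge\frac12\}$ carries at least half of the $\rho$-measure of $B_r$. Then $\operatorname{div}(ADg)=A:D^2g=0$.

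For small $t>0$, put $q=\max\{0,-\log(2g+2t)\}$. We follow Moser and test the equation with $\tau^2/(g+t)$, for a cutoff $\tau$. Using \eqref{eq:trace}, we obtain
\[
\int_{B_{\Gamma r/2}}VDq\cdot Dq\le Cr^{n-2}.
\]
The function $q\circ(D\bar v)^{-1}$ vanishes on a fixed fraction of $B'$. The $L^1$ Poincar\'e inequality on $B'$, a change of variables and \eqref{eq:trace} give
\[
\int_{B_{2r}}q\rho\le Cr\int_{B_{\Gamma r/2}}|VDq|\le Cr^n.
\]
Consequently,
\begin{equation}\label{eq:level}
\int_{B_{2r}\cap\{g<t\}}\rho\le\frac{Cr^n}{|\log t|}.
\end{equation}

Fix $x_1\in B_r$, and let $\bar v_1\ge0$ be $\bar v$ minus its tangent plane at $x_1$. Since $r\ge C\delta$, \eqref{eq:disp} gives $\bar v_1\ge c_1r^2$ on $\partial B_r(x_1)$. The function
\[
Z=1-\frac gt-\frac{\bar v_1}{c_1r^2}
\]
is nonpositive on $\partial B_r(x_1)$. It satisfies $A:D^2Z\ge-C\rho/r^2$, and $\{Z>0\}\subset\{g<t\}$. The ABP estimate \cite[Theorem 9.1]{GT} and \eqref{eq:level} give
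\[
Z(x_1)\le C|\log t|^{-1/n}.
\]
Fix $t$ so that this is at most $\frac12$. Then $g\ge t/2$ on $B_r$, which proves \eqref{eq:decay}.

\smallskip
\noindent\textbf{Step 2.} We prove a boundary estimate. Let $x\in\Omega$, $d=\dist(x,\partial\Omega)$ and $s\ge\delta$, with $B_s(x)\subset B_R(x_0)$. Put $M=\sup_{B_s(x)}|f|$. We claim that
\begin{equation}\label{eq:bdry}
|f(x)|\le C\Bigl(\frac{d+\delta}s\Bigr)^{1/n}M.
\end{equation}

Let $D=B_s(x)\cap\Omega$ and $\rho_0=\det D^2v_0$. In $D$ we have $\det D^2v_1=\rho_0$, so the arithmetic--geometric mean inequality gives $V_0:D^2f\ge0$. Let $\hat v$ be $v_0+2\delta^2$ minus the tangent plane of $u$ at $x$. Then $\hat v\ge c_1|\cdot-x|^2$ and $\hat v(x)\le4\delta^2$. The function $Z=f-M\hat v/(c_1s^2)$ is nonpositive on $\partial D$, and $V_0:D^2Z\ge-CM\rho_0/s^2$. Hence, wherever $D^2Z\le0$,
\[
\det(-D^2Z)\le(CM/s^2)^n\rho_0.
\]

Suppose $Z(x)>0$. The gradient image of the upper contact set of $Z$ contains the slopes of the cone over the convex set $D$ with vertex $(x,Z(x))$. As in Alexandrov's estimate, these slopes fill a set of measure at least $cZ(x)^n/(s^{n-1}d)$. Since $\int_D\rho_0\le Cs^n$, we get $Z(x)\le CM(d/s)^{1/n}$. This bounds $f(x)$ from above as in \eqref{eq:bdry}. Interchanging $v_0$ and $v_1$ gives the bound from below.

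\smallskip
\noindent\textbf{Step 3.} We may assume $r\le R/2$. Let $d_0=\dist(x_0,\R^n\setminus\Omega)$ and $s=\min\{\max\{r,d_0\},R/2\}$. Then
\[
\osc_{B_s(x_0)}f\le C(s/R)^{1/n}\sup_{B_R(x_0)}|f|.
\]
This is trivial if $s=R/2$, and otherwise it follows from \eqref{eq:bdry} with radius $R/2$. If $s>r$, then $B_s(x_0)\subset\Omega$, and iterating \eqref{eq:decay} gives
\[
\osc_{B_r(x_0)}f\le C(r/s)^\beta\osc_{B_s(x_0)}f
\]
for some $\beta\in(0,1/n]$. The two inequalities together prove the proposition.
\end{proof}

\end{document}
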